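\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\deff}{\stackrel{\rm def}{=}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\normg}[1]{\lVert#1\rVert_{G}}
\newcommand{\pair}[2]{\langle#1,#2\rangle}

\begin{document}
\title[Universality for self-avoiding walks]{Universality for self-avoiding
walks above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimensions $d\ge5$ the self-avoiding walk has purely
exponential growth and converges to Brownian motion, for every finite set of
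steps with the symmetries of the cubic lattice. For $d\ge6$ the same holds
for every step distribution with these symmetries and finite variance, and
for every strength of the repulsion.

No parameter is taken to be small or large. We derive an explicit criterion
for the convergence of the lace expansion and show that symmetry forces it
to hold. The one step set which escapes the criterion is the
nearest-neighbour one in five dimensions, where we appeal to the theorem of
Hara and Slade.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Results}

\subsection{Introduction}

Let $\Omega$ be a finite subset of $\Zd\setminus\{0\}$ which is invariant
under permutations and sign changes of the coordinates. The self-avoiding
walk with step set $\Omega$ is the uniform distribution on the $n$-step paths
which start at $0$, have steps in $\Omega$, and visit no point twice. More
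generally, one may weight the steps by a distribution $D$ and give each
self-intersection a factor $1-\lambda$, with $0<\lambda\le1$. The
universality hypothesis says that these choices do not affect the behaviour
on large scales. For $d\ge5$, all these walks should behave like Brownian
motion.

The main tool in high dimensions is the lace expansion of Brydges and Spencer
\cite{BS}. It expresses the total weight $C_n(x)$ of the $n$-step paths from
$0$ to $x$ through the convolution equation
\begin{equation}\label{recursion}
C_n=D*C_{n-1}+\sum_{m=2}^n\Pi_m*C_{n-m}.
\end{equation}
The $\Pi_m$ are given by an alternating series, and some small quantity is
needed to make it converge. In \cite{BS} this is $\lambda$. Slade
\cite{S1,S2} used $1/d$ instead. Another choice is $1/L$, for a step set
spread out over a large range $L$; see \cite{MS,HS,HHS}, and \cite{He} for
steps of unbounded range.

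The analysis of \eqref{recursion} has been refined many times. Bolthausen and
Ritzmann \cite{BR}, whose paper is our starting point, treat it by a fixed
point argument in $\Zd$ and obtain Gaussian pointwise estimates. Other
approaches are given in \cite{BHK} and, recently, in \cite{DMPS}. All of them
keep the small parameter. The outstanding result without one is the theorem
of Hara and Slade \cite{HSa,HSb} on the strictly self-avoiding
nearest-neighbour walk in $d\ge5$. As is pointed out in \cite{BR}, it rests on
computer-assisted estimates, and these are made for that particular model.
Numerical estimates also underlie the infrared bound of Handa, Kamijima and
Sakai \cite{HKS} for the body-centred cubic lattice in $d\ge6$. None of these
results covers the walk with range $L=2$ on $\Z^5$, say, or the
nearest-neighbour walk on $\Z^6$ with $\lambda=1/2$.

In this paper we treat all symmetric step sets in all dimensions $d\ge5$. For
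$d\ge6$ we treat all symmetric step distributions and all $\lambda$. The
reason that this is possible is that a symmetric distribution on
$\Zd\setminus\{0\}$ is always at least as spread out as the nearest-neighbour
one, in a precise sense. We apply this not only to $D$, but also to the
unknown measures which occur inside the lace expansion diagrams. Together with
a one-sided estimate for the diagrams, it gives a convergence criterion with a
generous constant. The numerical input consists of four classical
one-dimensional integrals; all other calculations can be followed by hand.

The criterion does not reach the nearest-neighbour walk in $d=5$. For this one
step set Theorem \ref{thm-lattice} below is the theorem of Hara and Slade,
which we quote. Intermediate values of $\lambda$ for this walk, and
five-dimensional weighted walks close to it, remain open. Nor do we prove
pointwise error estimates of the kind found in \cite{BR}.

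\subsection{The Objects of the Self-Avoiding Walk}

We first state the result for the classical model.

\begin{thm}\label{thm-lattice}
Let $d\ge5$, and let $\Omega\subset\Zd\setminus\{0\}$ be any nonempty finite
set which is invariant under permutations and sign changes of the coordinates.
There are positive constants $\alpha$, $\mu_\Omega$ and $\delta$ such that the
number of $n$-step self-avoiding walks with steps in $\Omega$ is
$\alpha\mu_\Omega^n(1+o(1))$. Under the uniform distribution on these walks,
$\E\abs{\omega(n)}^2=d\delta n(1+o(1))$, and
$(\omega(\lfloor nt\rfloor)/\sqrt{\delta n})_{0\le t\le1}$ converges in law to
standard Brownian motion.
\end{thm}

For the general result, fix a finite subgroup $\Gamma$ of $GL_d(\Z)$ which
contains $-\mathrm{Id}$ and is such that the orbit of every
$x\in\Zd\setminus\{0\}$ spans $\R^d$. The group in Theorem
\ref{thm-lattice} is an example. So is the point group of any irreducible root
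lattice, written in a lattice basis. Let $\cD$ be the set of
$\Gamma$-invariant probability measures on $\Zd\setminus\{0\}$.

Fix $D\in\cD$ and $\lambda\in(0,1]$. For a path $\omega$ let $D(\omega)$ be
the product of the $D$-probabilities of its steps, let $U_{st}$ be the
indicator of $\omega(s)=\omega(t)$, and put
\begin{equation*}
K[a,b]\deff\prod_{a\le s<t\le b}(1-\lambda U_{st}),\qquad
C_n(x)\deff\sum_{\substack{\omega:0\to x\\ \abs{\omega}=n}}D(\omega)K[0,n].
\end{equation*}
Let $c_n$ be the total mass of $C_n$. The $n$-step walk has the law
$D(\omega)K[0,n]/c_n$. Since $c_{n+m}\le c_nc_m$, the limit
$\mu\deff\lim c_n^{1/n}$ exists, and $\mu^n\le c_n\le1$. Repeating a single
step shows that $\mu>0$. We put $z_c\deff1/\mu$ and
\begin{equation*}
G_z\deff\sum_{n\ge0}z^nC_n,\qquad H_z\deff G_z-\delta_0,\qquad
\chi(z)\deff\sum_{n\ge0}z^nc_n.
\end{equation*}

We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ and
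$\pair fh=\sum_xf(x)h(x)$, and $y_\pm$ for the positive and negative parts of
a number $y$. An unadorned $\int$ is the average over $[-\pi,\pi]^d$. Our
criterion involves the bubble diagram of the random walk,
\begin{equation*}
\cB(D)\deff\sum_{n\ge2}(n-1)D^{*n}(0)=\int g(\hat D),
\qquad\text{where}\quad g(y)\deff\frac{y^2}{(1-y)^2}.
\end{equation*}

\begin{thm}\label{thm-main}
Let $D\in\cD$ and $\lambda\in(0,1]$ be arbitrary. Assume that $d\ge6$, or that
$d=5$ and $\cB(D)\le0.28$. Then $\sum_xG_{z_c}(x)^2<\infty$,
\begin{equation}\label{main1}
0<\hat G_z(k)\le\frac{10}{9}\,\frac1{1-\hat D(k)}\qquad(1\le z<z_c),
\end{equation}
and there is an $\alpha\in[1,1.347]$ with
\begin{equation}\label{main2}
c_n=\alpha\mu^n(1+o(1)).
\end{equation}
If $D$ has finite variance, then the covariance matrix of $\omega(n)/\sqrt n$
converges to a positive definite matrix $\Sigma$, and
$(\omega(\lfloor nt\rfloor)/\sqrt n)_{0\le t\le1}$ converges in law to
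Brownian motion with covariance $\Sigma$.
\end{thm}

Convergence in law refers to the Skorokhod topology. Note that \eqref{main1}
and \eqref{main2} need no moment assumption, and that the numerical constants
in them do not depend on the model. In $d=5$ the condition on $\cB(D)$ holds
for the uniform distribution on every step set of Theorem \ref{thm-lattice},
apart from the dilates of the nearest-neighbour set.

\subsection{Strategy and Motivation of the Approach}

The lace expansion gives $1/\hat G_z=1/\chi+\psi_+-\psi_-$. Here $\psi_+\ge0$
comes from $D$ and the diagrams of even order, and $\psi_-\ge0$ from the
diagrams of odd order. We show that $\psi_-\le\psi_+/10$, by a continuity
argument in $z$ as in \cite{S1}. The first diagram which contributes to
$\psi_-$ has three loops, so this is plausible even when one loop is not very
small. The difficulty is to estimate $\psi_-$ without losing large constants,
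while knowing nothing about $D$ except its symmetry.

Each diagram in $\psi_-$ carries a weight $1-\cos k\cdot x$. It is customary
to move the weight onto a single line and to bound a second difference of
$\hat G$ in absolute value, see \cite[Chapter 5]{S3}. We observe instead that
the rest of the diagram, summed over all odd orders, is dominated by a
convolution square $F*F$. This function is positive definite, so we only need
an \emph{upper} bound for the second difference, and the convexity of
$t\mapsto1/t$ provides one with constant $1$. What remains are integrals of
Fourier transforms of invariant measures. We bound them by the comparison
with simple random walk in Lemma \ref{lem-compare}.

This is carried out in Section \ref{sec-conv}. In Section \ref{sec-clt} we
pass to walks of fixed length. As in \cite{BR}, we first determine the mass
constants and then the distributions. Section \ref{sec-appl} verifies the
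criterion. The appendices contain the random walk estimates and the facts on
the lace expansion which we use.

\section{Convergence of the Expansion}\label{sec-conv}

In this section and the next we assume
\begin{equation}\label{assume}
d=5\text{ and }\cB(D)\le0.28,\qquad\text{or}\qquad
d\ge6\text{ and }\cB(D)\le0.281.
\end{equation}
We fix the constants
\begin{equation}\label{constants}
B\deff0.347,\quad r\deff0.394,\quad W\deff0.42,\qquad
\varepsilon\deff\frac{WB^2}{(1-r^2)^4}<0.0994.
\end{equation}
We usually suppress $z$. With the nonnegative lace functions
$\Pi^{(N)}=\sum_mz^m\Pi_m^{(N)}$ of Appendix \ref{app-lace}, define
\begin{gather*}
P^+\deff zD+\sum_{N\text{ even}}\Pi^{(N)},\qquad
P^-\deff\sum_{N\text{ odd}}\Pi^{(N)},\\
\psi_\pm(k)\deff\sum_xP^\pm(x)(1-\cos k\cdot x).
\end{gather*}
For $0\le z<z_c$ let
\begin{equation*}
\Theta(z)\deff\sup_k\,\abs{\hat G_z(k)}\bigl[(1-z)_++z(1-\hat D(k))\bigr].
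\end{equation*}

\begin{prop}\label{prop-conv}
For $z<z_c$ we have $\hat G>0$ and $\Theta(z)\le10/9$. For $z\le z_c$,
\begin{gather}
\norm H_2^2\le B,\qquad \psi_-\le\psi_+/10,\qquad
z(1-\hat D)\le\psi_+\le4z(1-\hat D),\label{conv1}\\
\sum_{N\ge1}\sum_{m\ge2}(m-1)z^m\norm{\Pi^{(N)}_m}_1\le3/2.\label{conv2}
\end{gather}
\end{prop}

We prove this with the help of four lemmas. \emph{In all four we assume that
$z<z_c$ and $\Theta(z)\le10/9$.}

\subsection{Bounds for a Single Loop}

For $x\ne0$ let $\beta_x\in\cD$ be the uniform distribution on the orbit of
$x$. Every invariant $R\in\ell^1(\Zd)$ satisfies
\begin{equation}\label{orbit}
R(x)=\pair{\beta_x}R=\int\hat\beta_x\hat R.
\end{equation}
On invariant functions $f\in\ell^1(\Zd)$ we introduce the seminorm
\begin{equation*}
\normg f\deff\sup_{x\ne0}
\Bigl(\int(\hat\beta_x)_+\,\hat f^2\,\hat G^2\Bigr)^{1/2}.
\end{equation*}

\begin{lem}\label{lem-loop}
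We have
\begin{itemize}
\item[(i)] $\norm H_2^2\le B$ and $H(0)\le(1-\lambda)\sqrt B$,
\item[(ii)] $\lambda\norm{H*G}_\infty\le r$,
\item[(iii)] $\normg\varphi^2\le W$ for all $\varphi\in\cD$, and
$\normg{\delta_0}\le0.86$.
\end{itemize}
\end{lem}

\begin{proof}
Put $y=\min(z,1)\hat D$. Then $g(y)\le g(\hat D)$, and $\Theta(z)\le10/9$
gives
\begin{equation*}
\abs{\hat G}\le\frac{1}{0.9\,(1-y)},\qquad
\abs{z\hat D\hat G}\le\frac{\abs y}{0.9\,(1-y)}.
\end{equation*}
Dropping the factors of $K[0,n]$ which involve time $0$ gives $H\le zD*G$.
Keeping the factor $1-\lambda U_{0n}$ gives
$H(0)\le(1-\lambda)\,z(D*G)(0)$. Since
$\norm{zD*G}_2^2\le\cB(D)/0.81\le B$, we obtain (i).

For the other parts we use that for all real $t,y<1$,
\begin{equation}\label{young}
\frac{ty}{(1-y)^2}\le g(y)+\frac{t^2}{4(1-t)},\qquad
\frac{t}{(1-y)^2}\le g(y)+\frac t{1-t}.
\end{equation}
Indeed, with $s=y/(1-y)$, subtracting $g(y)=s^2$ from the left-hand sides
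leaves $ts-(1-t)s^2$ and $t+2ts-(1-t)s^2$, and we maximize over $s$.

Let $q=\min(d,6)$. For $x\ne0$ we combine \eqref{orbit}, the first inequality
in \eqref{young} (whose right-hand side is nonnegative) and Lemma
\ref{lem-numbers}:
\begin{equation*}
(H*G)(x)\le\int\hat\beta_x\,z\hat D\hat G^2
\le\frac1{0.81}\int\frac{(\hat\beta_xy)_+}{(1-y)^2}
\le\frac{\cB(D)+\rho_q/4}{0.81}\le r.
\end{equation*}
At the origin, (i) gives
\begin{equation*}
\lambda(H*G)(0)=\lambda H(0)+\lambda\norm H_2^2
\le\lambda(1-\lambda)\sqrt B+\lambda B
\le\frac{(B+\sqrt B)^2}{4\sqrt B}<r.
\end{equation*}
This proves (ii). The second inequality in \eqref{young}, with
$t=(\hat\beta_x)_+\hat\varphi^2$ and with $t=(\hat\beta_x)_+$, and Lemma
\ref{lem-numbers} give
\begin{equation*}
\normg\varphi^2\le\frac{\cB(D)+w_q}{0.81}\le W,\qquad
\normg{\delta_0}^2\le\frac{\cB(D)+0.315}{0.81}\le0.86^2.\qedhere
\end{equation*}
\end{proof}

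The diagrams are built from the nonnegative invariant functions
\begin{equation}\label{fdef}
f_{-1}\deff\delta_0,\qquad f_0\deff\lambda H^2,\qquad
f_j\deff\lambda H\cdot(G*f_{j-1})\quad(j\ge1).
\end{equation}

\begin{lem}\label{lem-chain}
For $j\ge0$ we have $\norm{f_j}_1\le\lambda Br^j$ and
$\normg{f_j}\le\sqrt W\,Br^j$.
\end{lem}

\begin{proof}
The first bound follows from Lemma \ref{lem-loop} and
$\norm{f_j}_1=\lambda\pair{H*G}{f_{j-1}}$. Next,
$f_0(0)\le(1-\lambda)B$, and for $j\ge1$,
\begin{equation*}
f_j(0)\le H(0)\norm G_\infty\norm{f_{j-1}}_1
\le(1-\lambda)\sqrt B(1+\sqrt B)Br^{j-1}\le3(1-\lambda)Br^j.
\end{equation*}
Away from the origin, $f_j$ is a multiple of an element of $\cD$. By Lemma
\ref{lem-loop}(iii),
\begin{equation*}
\normg{f_j}\le\sqrt W\,\norm{f_j}_1+(0.86-\sqrt W)f_j(0).
\end{equation*}
Since $3(0.86-\sqrt W)\le\sqrt W$, the second bound follows.
\end{proof}

\subsection{Closing the Argument}

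By \eqref{Pi1}, \eqref{endline} and Lemma \ref{lem-chain}, the functions
$P^\pm$ are summable. So \eqref{recursion} yields
$\hat G\,(1-\hat P^++\hat P^-)=1$. The real continuous function $\hat G$
therefore has no zeros. As $\hat G(0)=\chi>0$, we conclude that
\begin{equation}\label{inverse}
\hat G>0\qquad\text{and}\qquad 1/\hat G=1/\chi+\psi_+-\psi_-.
\end{equation}
The next lemma is the one-sided estimate described in the introduction. Put
\begin{equation*}
V_k(x)\deff(1-\cos k\cdot x)\,G(x).
\end{equation*}

\begin{lem}\label{lem-key}
For nonnegative invariant $f,h\in\ell^1(\Zd)$ and all $k$,
\begin{equation*}
\pair{V_k}{f*f}\le\normg f^2\,\psi_+(k),\qquad
\pair{V_k}{f*h}\le2\normg f\normg h\,\psi_+(k).
\end{equation*}
\end{lem}

\begin{proof}
For $a,b>0$ we have $a-b\le a^2(1/b-1/a)$. Hence, by \eqref{inverse},
\begin{align*}
\hat V_k(l)&=\hat G(l)-\tfrac12\hat G(l+k)-\tfrac12\hat G(l-k)\\
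&\le\hat G(l)^2\Bigl[\frac1{2\hat G(l+k)}+\frac1{2\hat G(l-k)}
-\frac1{\hat G(l)}\Bigr]\\
&=\hat G(l)^2\sum_x(P^+-P^-)(x)(1-\cos k\cdot x)\cos l\cdot x.
\end{align*}
We multiply by $\hat f(l)^2\ge0$ and integrate over $l$. With $R=f*f*G*G$
this gives
\begin{equation*}
\pair{V_k}{f*f}\le\sum_{x\ne0}(P^+-P^-)(x)(1-\cos k\cdot x)R(x).
\end{equation*}
Since $R\ge0$ we may drop $P^-$, and $R(x)\le\normg f^2$ by \eqref{orbit}.
This is the first inequality. For the second, apply the first to $tf+h$, use
$2t\,f*h\le(tf+h)*(tf+h)$, and optimize over $t>0$.
\end{proof}

\begin{lem}\label{lem-improve}
The bounds \eqref{conv1} and \eqref{conv2} hold, and
$\Theta(z)\le1/(1-\varepsilon)$.
\end{lem}

\begin{proof}
Put $F=\sum_{a\ge0}(a+1)f_{2a}$ and $F'=\sum_{a\ge0}(a+1)f_{2a-1}$. By Lemmas
\ref{lem-loop} and \ref{lem-chain},
\begin{equation*}
\normg F\le\frac{\sqrt W\,B}{(1-r^2)^2}=\sqrt\varepsilon,\qquad
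\normg{F'}\le0.86+\sqrt W\,B\sum_{a\ge1}(a+1)r^{2a-1}\le1.1.
\end{equation*}
The function $\Pi^{(1)}$ lives at the origin and does not contribute to
$\psi_-$. We sum the bounds of Lemma \ref{lem-weighted} over all orders and
use $a+b+1\le(a+1)(b+1)$. Then Lemma \ref{lem-key} gives
\begin{align*}
\psi_-(k)&\le\pair{V_k}{F*F}\le\varepsilon\,\psi_+(k),\\
\psi_+(k)-z(1-\hat D(k))&\le\pair{V_k}{F'*F}\le0.7\,\psi_+(k).
\end{align*}
This proves \eqref{conv1}. Since $c_n\le1$ we have $1/\chi\ge(1-z)_+$, so
\eqref{inverse} gives
\begin{equation*}
1/\hat G\ge(1-z)_++(1-\varepsilon)z(1-\hat D),
\end{equation*}
and hence the bound on $\Theta$.

It remains to prove \eqref{conv2}. Summing \eqref{Pi1} over $j$ shows that
the term $N=1$ is at most $\norm H_2^2\le B$. For $N\ge2$ we bound $m-1$ by
$m$ and apply $z\partial_z$ to \eqref{diagram}. This replaces one of the
$2N-1$ lines by $\sum_nnz^nC_n$. As $C_n\le C_j*C_{n-j}$ for $1\le j\le n$,
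the new line is at most $H*G\le r/\lambda$. We estimate the three kinds of
lines by \eqref{endline}--\eqref{innerline} and Lemma \ref{lem-chain}.

An end line contributes at most $Br^{N-1}$, and a $G$-line at most
$B^2r^{N-2}\le Br^{N-1}$. By the Cauchy--Schwarz inequality, an inner line
contributes at most $\lambda\norm G_2^2B^2r^{N-3}$. This is at most
$4Br^{N-1}$, because
\begin{equation*}
\lambda\norm G_2^2=\lambda\bigl(1+2H(0)+\norm H_2^2\bigr)
\le1+\tfrac12\sqrt B+B<1.65.
\end{equation*}
For $N=2$ there are three end lines. For $N\ge3$ there are four end lines,
$N-2$ $G$-lines and $N-3$ inner lines. So the sum in \eqref{conv2} is at most
\begin{equation*}
B\Bigl[1+3r+\sum_{N\ge3}5(N-2)r^{N-1}\Bigr]
=B\Bigl[1+3r+\frac{5r^2}{(1-r)^2}\Bigr]<\frac32.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-conv}]
The map $z\mapsto G_z$ is continuous from $[0,z_c)$ to $\ell^1(\Zd)$, so
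$\Theta$ is continuous. We have $\Theta(0)=1$, and by Lemma
\ref{lem-improve}, $\Theta$ takes no value in the nonempty interval
$(1/(1-\varepsilon),10/9]$. Hence $\Theta\le10/9$ on $[0,z_c)$, and the four
lemmas apply for all $z<z_c$. The bounds \eqref{conv1} and \eqref{conv2}
extend to $z_c$ by monotone convergence.
\end{proof}

\section{Mass Constants and the Central Limit Theorem}\label{sec-clt}

We remove the exponential growth by setting $A_n\deff\mu^{-n}C_n$,
$P_1\deff\bar P_1\deff D/\mu$, and
\begin{equation*}
P_m\deff\mu^{-m}\Pi_m,\qquad
\bar P_m\deff\mu^{-m}\sum_N\Pi_m^{(N)}\qquad(m\ge2).
\end{equation*}
The total masses are called $a_n$, $p_m$ and $\bar p_m$. Then
$\abs{P_m}\le\bar P_m$, and by \eqref{recursion} and \eqref{conv2},
\begin{equation}\label{renewal}
A_n=\sum_{m=1}^nP_m*A_{n-m},\qquad a_n\ge1,\qquad\sum_mm\bar p_m<\infty.
\end{equation}

\subsection{Determining the Mass Constants}

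\begin{prop}\label{prop-mass}
The limit $\alpha=\lim a_n$ exists and lies in $[1,1+B]$. It is given by
$1/\alpha=\sum_mmp_m$.
\end{prop}

\begin{proof}
Let $a(s)=\sum a_ns^n$ and $p(s)=\sum p_ms^m$. Then $p$ is continuously
differentiable on the closed unit disc, and $a=1/(1-p)$ in the open disc.
Since $a_n\ge1$, we have $p(1)=1$.

We bound $p'(1)$ from below with the well-known bubble inequality (see
\cite{BFF} and \cite[Section 1.5]{MS}),
\begin{equation}\label{bubble}
\chi^2\le(1+B)\,(z\chi)'\qquad(z<z_c).
\end{equation}
Here is the proof in our setting. The total weight of all pairs of walks
$\omega,\omega'$ from the origin is $\chi^2$. Inserting the factor
$\prod_{s,t\ge1}(1-\lambda1_{\omega(s)=\omega'(t)})$ gives $(z\chi)'$. By
telescoping in lexicographic order, one minus this factor is at most
\begin{equation*}
\sum_{s,t\ge1}1_{\omega(s)=\omega'(t)}
\prod_{s'>s,\,t'>t}\bigl(1-\lambda1_{\omega(s')=\omega'(t')}\bigr).
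\end{equation*}
Cutting the walks at $s$ and $t$ gives
$\chi^2-(z\chi)'\le\norm H_2^2\,(z\chi)'$, and \eqref{bubble} follows. In terms
of $p$ it reads $1\le(1+B)(1-p(s)+sp'(s))$ for $0<s<1$. Hence $p'(1)>0$, and
\begin{equation*}
\alpha\deff1/p'(1)=\lim_{t\uparrow1}(1-t)a(t)\in[1,1+B].
\end{equation*}

Next we exclude oscillations. Suppose that $p(s_0)=1$ for some $s_0\ne1$ on
the unit circle. By \eqref{conv2},
\begin{equation*}
\abs{p'(s_0)}=\Bigl|p(s_0)+\sum_{m\ge2}(m-1)p_ms_0^m\Bigr|\le5/2,
\end{equation*}
so $\liminf_{t\uparrow1}(1-t)\abs{a(ts_0)}\ge2/5$. On the other hand,
$a(s)-1/(1-s)$ has nonnegative coefficients, so
\begin{equation*}
\limsup_{t\uparrow1}(1-t)\abs{a(ts_0)}
\le\lim_{t\uparrow1}(1-t)\Bigl(a(t)-\frac1{1-t}\Bigr)=\alpha-1\le B<2/5.
\end{equation*}
This is a contradiction.

Thus $(1-p(s))/(1-s)=\sum_{j\ge0}s^j\sum_{m>j}p_m$ has absolutely summable
coefficients and no zero in the closed disc. By Wiener's lemma, its reciprocal
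$(1-s)a(s)$ has absolutely summable coefficients too. Their partial sums are
the $a_n$, and their sum is $\alpha$.
\end{proof}

\subsection{Convergence to Brownian Motion}

\begin{prop}\label{prop-clt}
If $D$ has finite variance, the last assertion of Theorem \ref{thm-main}
holds with $\Sigma=\alpha\sum_m\sum_xxx^{T}P_m(x)$.
\end{prop}

\begin{proof}
At $z=z_c$, \eqref{conv1} gives $\psi_++\psi_-\le5z_c(1-\hat D)$. Letting
$k\to0$ along the coordinate axes, Fatou's lemma shows that
\begin{equation}\label{second}
\sum_m\sum_x\abs x^2\bar P_m(x)<\infty.
\end{equation}
We also have $\psi_+-\psi_-\ge0.9(1-\hat D)$, so
$k\cdot\Sigma k\ge0.9\sum_x(k\cdot x)^2D(x)$. The support of $D$ spans $\R^d$,
and therefore $\Sigma$ is positive definite.

\emph{Covariance.} All measures in \eqref{renewal} are even. Taking second
moments and solving the resulting recursion gives
\begin{equation*}
\sum_xxx^TA_n(x)=\sum_{i+m+j=n}a_ia_j\sum_xxx^TP_m(x)
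=n\,(\alpha\Sigma+o(1)).
\end{equation*}
We divide by $na_n$ to obtain the convergence of the covariance.

\emph{The endpoint.} Fix $k$ and put $\kappa=\frac12k\cdot\Sigma k$. For a
large integer $L$ let $u_n=\hat A_n(k/\sqrt L)$ and
$e_m=L(p_m-\hat P_m(k/\sqrt L))$. Comparing the generating functions of
$(u_n)$ and $(a_n)$, we find
\begin{equation*}
u_n=a_n-\frac1L\sum_{j<n}h_{n-j}u_j,\qquad\text{where}\quad
h_n=\sum_{m=1}^ne_ma_{n-m}.
\end{equation*}
By \eqref{second} and dominated convergence, $h_n$ is bounded uniformly in
$n$ and $L$, and $h_n\to\kappa$ as $n,L\to\infty$. Also $\abs{u_j}\le a_j$. So
$v_n=u_n-a_n+\alpha$ satisfies
\begin{equation*}
v_n=\alpha-\frac\kappa L\sum_{j<n}v_j+o(1),
\end{equation*}
uniformly in $n\le L$ as $L\to\infty$. Gronwall's inequality gives
$v_n=\alpha(1-\kappa/L)^n+o(1)$. Hence
\begin{equation}\label{endpoint}
\hat A_n(k/\sqrt L)\to\alpha e^{-\kappa t}\qquad\text{if }n/L\to t>0,\ n\le L.
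\end{equation}

\emph{Finite-dimensional distributions.} The rest of the argument follows
Slade \cite{S2}. Let $0=t_0<\dots<t_l\le1$, and let
$0=n_0<\dots<n_l\le L$ satisfy $n_j/L\to t_j$. We claim that
\begin{multline}\label{fdd}
\mu^{-n_l}\sum_{\abs\omega=n_l}D(\omega)K[0,n_l]
\prod_{j=1}^le^{ik_j\cdot(\omega(n_j)-\omega(n_{j-1}))/\sqrt L}\\
\longrightarrow\alpha\prod_{j=1}^le^{-(t_j-t_{j-1})k_j\cdot\Sigma k_j/2}.
\end{multline}
For $l=1$ this is \eqref{endpoint}. For $l>1$ we insert \eqref{block} with
$t=n_1$. The terms with a middle block of length $m$ contribute at most
$m\bar p_m\sup_na_n^2$ in absolute value, which is summable. So we may let
$L\to\infty$ for fixed $m$. There are then $m$ positions of the block, and for
each of them the sum over paths factorizes into three parts. The first part
converges by \eqref{endpoint}, the second tends to $p_m$ by dominated
convergence, and the third converges by induction on $l$. The limit is the
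product in \eqref{fdd} multiplied by $\alpha^2\sum_mmp_m=\alpha$, as claimed.

\emph{Tightness.} For $i\le j\le l\le n$, we cut the $n$-step walk at these
three times and drop the interaction between the pieces. Since $a_n$ is
bounded above and below and $\sum_x\abs x^2A_n(x)=O(n)$, we get
\begin{equation*}
\E\bigl[\abs{\omega(j)-\omega(i)}^2\abs{\omega(l)-\omega(j)}^2\bigr]
\le\mathrm{const}\,(j-i)(l-j).
\end{equation*}
Together with \eqref{fdd} for $n_l=L$, this gives convergence in law by
\cite[Theorem 13.5]{Bi}.
\end{proof}

\section{Application to Symmetric Step Distributions}\label{sec-appl}

It remains to verify \eqref{assume}, which is a statement about the random
walk alone. We use the variables $X_q$ and the numbers $\rho_q$, $\cB_q$ of
Appendix \ref{app-srw}.

\subsection{Six and More Dimensions}

\begin{lem}\label{lem-six}
If $d\ge6$, then $\cB(D)\le0.281$ for every $D\in\cD$.
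\end{lem}

\begin{proof}
We have $g''(y)=(2+4y)/(1-y)^4$. This is nonnegative for $y\ge-1/2$, and at
least $-2y^2/5$ for $-1\le y\le-1/2$. So $g(y)+y_-^4/30$ is convex, and Lemma
\ref{lem-compare} gives $\cB(D)\le\cB_6+\E X_6^4/60<0.281$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-six}, \eqref{assume} holds. The theorem now follows from
Propositions \ref{prop-conv}, \ref{prop-mass} and \ref{prop-clt}.
\end{proof}

\subsection{Five Dimensions}

Now $d=5$, and $\Gamma$ is the group of permutations and sign changes. For a
finite invariant set $\Omega$ let $D_\Omega$ be the uniform distribution on
it. We call an orbit \emph{axial} if it contains a point $(a,0,0,0,0)$, and
\emph{diagonal} if it contains a point $(b,b,0,0,0)$.

\begin{prop}\label{prop-five}
Unless $\Omega$ is a single axial orbit, $\cB(D_\Omega)\le0.28$.
\end{prop}

We shall work with the convex nondecreasing function
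\begin{equation*}
\Psi(y)\deff g(y_+)-y_+^2=\sum_{n\ge3}(n-1)y_+^n
\end{equation*}
and with $\Lambda(\Omega)\deff\int\Psi(\hat D_\Omega)$. Since
$\Psi(y)\le g(y)\le y^2+\Psi(y)$, we have
\begin{equation}\label{BLambda}
\Lambda(\Omega)\le\cB(D_\Omega)\le\abs\Omega^{-1}+\Lambda(\Omega).
\end{equation}
Dilating $\Omega$ does not change the law of $\hat D_\Omega$, so we may divide
out common factors of the coordinates. Below, $X=X_5$, the $\theta_i$ are
uniform angles and the $\sigma_i$ are uniform signs, all independent. The
first lemma treats four reference variables.

\begin{lem}\label{lem-ref}
Let $Y=\frac15\sum_{i=1}^5\sigma_i\cos^2\theta_i$. Then
\begin{gather*}
\E\Psi(X)\le0.551,\qquad\E\Psi(X^2)\le0.207,\\
\E\Psi(\cos\theta_1\cdots\cos\theta_5)\le0.16,\qquad\E\Psi(Y)\le0.22.
\end{gather*}
\end{lem}

\begin{proof}
We have $\E\abs X^3\le(\E X^2\,\E X^4)^{1/2}\le0.052$. Jensen's inequality for
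the law of $X$ weighted by $X^2$ gives $\E g(-X_-)\ge0.05/1.52^2$. Hence
\begin{equation*}
\E\Psi(X)=\cB_5-\E g(-X_-)-0.05\le0.551.
\end{equation*}
The series for $\Psi$ gives
$\E\Psi(X^2)=(\cB_5-\rho_5)/2-\E X^4\le0.207$.

Let $\gamma_n=\E\abs{\cos\theta_1}^n$. Since
$\gamma_{n+2}/\gamma_n=(n+1)/(n+2)$, the numbers $(n+\frac12)\gamma_n^2$
increase along each parity class. Their limit is $2/\pi$. So the third
expectation is at most
\begin{equation*}
\tfrac12(2/\pi)^{5/2}\sum_{n\ge3}(n-1)(n+\tfrac12)^{-5/2}
\le0.1617\,(0.260+0.725)<0.16.
\end{equation*}
Here we added the terms with $n\le6$ and bounded the others by the integral
over $[6,\infty)$.

Finally, $\sigma_1\cos^2\theta_1$ has the law of
$(\sigma_1+\cos\theta_1)/2$. So $Y$ has the law of $(Z+X)/2$, where $Z$ is the
mean of five independent signs. We condition on $Z$. For $Z=1$ we use
$g((1+X)/2)=1+4\sum_nnX^n$ and obtain
$1+4(\cB_5+\rho_5)-0.275\le3.841$. For $Z=3/5$ and $Z=1/5$, the function
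$h(x)=g((Z+x)/2)$ has nonnegative Taylor coefficients $h_j$, so
\begin{equation*}
\E h(X)\le h_0+0.1\,h_2+0.027\,\bigl[\tfrac12h(1)+\tfrac12h(-1)-h_0-h_2\bigr].
\end{equation*}
This is at most $0.517$ and $0.077$, respectively. To pass from $g$ to $\Psi$
we may subtract $(Z/2)^2$, by Jensen's inequality. For $Z<0$ we have
$(Z+X)_+/2\le0.4X_+$, which gives the bound $\Psi(0.4)\,\E X_+^2\le0.015$.
Altogether,
\begin{equation*}
\E\Psi(Y)\le\tfrac1{32}\,(3.841+5\cdot0.427+10\cdot0.067+16\cdot0.015)<0.22.
\qedhere
\end{equation*}
\end{proof}

The next observation is in the spirit of the Littlewood--Offord lemma
\cite{Er}.

\begin{lem}\label{lem-parity}
Suppose that every nonzero coordinate of every point of $\Omega$ has modulus
$a$ or $b$, where $a$ and $b$ are coprime. In each step replace an odd modulus
by $1$ and an even modulus by $2$. This does not decrease $\cB$.
\end{lem}

\begin{proof}
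Condition on the moduli of all coordinates of $n$ steps. The coordinates of
the sum are then independent and of the form $a\xi+b\xi'$, where $\xi$ and
$\xi'$ are independent sums of signs. Such a coordinate vanishes with
probability $\sum_j\mathbb P(\xi=bj)\,\mathbb P(\xi'=aj)$. Within a parity
class, $\mathbb P(\xi=i)$ is nonincreasing in $\abs i$. So the replacement
does not decrease any return probability.
\end{proof}

\begin{lem}\label{lem-orbits}
The following bounds hold.
\begin{center}
\begin{tabular}{llccc}
&$\Omega$&$\abs\Omega\ge$&$\Lambda(\Omega)\le$
&$\abs\Omega(\Lambda(\Omega)-0.28)\le$\\ \hline
\textup{(a)}&one axial orbit&$10$&$0.551$&$2.71$\\
\textup{(b)}&two or more axial orbits&$20$&$0.22$&$-1.2$\\
\textup{(c)}&one diagonal orbit&$40$&$0.207$&$-2.92$\\
\textup{(d)}&orbit of $(a,b,0,0,0)$, $0<a<b$&$80$&$0.232$&$-3.84$\\
\textup{(e)}&any other orbit&$32$&$0.16$&$-3.84$
\end{tabular}
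\end{center}
\end{lem}

\begin{proof}
(a) Here $\abs\Omega=10$, and $\hat D_\Omega$ has the law of $X$.

(b) By convexity it suffices to treat two orbits, with coprime lengths
$a\ne b$. Then $\hat D_\Omega$ is the mean of five independent copies of
$\eta=(\cos a\theta+\cos b\theta)/2$. The convex order is preserved under
independent sums. So it is enough to show that $\eta$ is dominated by
$\sigma\cos^2\theta$ in the convex order.

Suppose that $a$ is odd and $b$ is even, or conversely. Shifting $\theta$ by
$\pi$ shows that $\eta$ has the law of $(\sigma\cos a\theta+\cos b\theta)/2$
in the first case. This is dominated by $(\sigma+\cos b\theta)/2$, which has
the law of $\sigma\cos^2\theta$. The converse case is the same. If both are
odd, then $\eta$ is symmetric, and
\begin{equation*}
\abs\eta=\bigl|\cos\tfrac{a+b}2\theta\,\cos\tfrac{a-b}2\theta\bigr|
\le\tfrac12\cos^2\tfrac{a+b}2\theta+\tfrac12\cos^2\tfrac{a-b}2\theta.
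\end{equation*}
The claim follows, because $\Phi(t)+\Phi(-t)$ is convex and nondecreasing in
$t\ge0$ for every convex $\Phi$.

(c) Let $S$ and $Q$ be the means of the five numbers $\cos k_i$ and
$\cos^2k_i$. For the orbit of $(1,1,0,0,0)$ we have
$\hat D_\Omega=(5S^2-Q)/4\le S^2$.

(d) We may assume that $a$ and $b$ are coprime. If both are odd, then
\eqref{BLambda}, Lemma \ref{lem-parity} and (c) give
$\Lambda(\Omega)\le1/40+0.207$. Otherwise, after renaming, $a$ is odd and $b$
is even. The function $\hat D_\Omega$ is the average, over all permutations of
the coordinates, of $\frac15\sum_i\cos ak_i\cos bk_{i+1}$, with indices modulo
$5$. Shifting $k_i$ by $\pi$ changes the sign of the $i$th term only. Hence
\begin{equation*}
\Lambda(\Omega)\le\int M\bigl((\abs{\cos ak_i\cos bk_{i+1}})_i\bigr),
\qquad M(t)\deff\E\Psi\Bigl(\frac15\sum_i\sigma_it_i\Bigr).
\end{equation*}
The function $M$ is convex, and nondecreasing in each $t_i\ge0$. Using
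$\abs{uv}\le(u^2+v^2)/2$ we obtain $\Lambda(\Omega)\le\E\Psi(Y)$.

(e) Now $\Omega$ is the orbit of a point $x$ with at most two zero
coordinates, and $\hat D_\Omega$ is the average of $\prod_i\cos x_ik_{\pi(i)}$
over all permutations $\pi$. Pair each zero coordinate with a different
nonzero one, and first average over the exchanges within these pairs. A pair
then gives a factor $(\cos x_ik+\cos x_ik')/2$, which has the law of
$\cos\theta_1\cos\theta_2$. So $\hat D_\Omega$ is an average of functions with
the law of $\cos\theta_1\cdots\cos\theta_5$, and Jensen's inequality applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-five}]
Divide $\Omega$ into parts $\Omega_i$: the union of its axial orbits, if there
are any, and the remaining orbits one by one. By \eqref{BLambda} and
convexity,
\begin{equation*}
\abs\Omega\bigl(\cB(D_\Omega)-0.28\bigr)
\le1+\sum_i\abs{\Omega_i}\bigl(\Lambda(\Omega_i)-0.28\bigr).
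\end{equation*}
By Lemma \ref{lem-orbits}, the right-hand side is negative unless $\Omega$
consists of one axial orbit and at most one diagonal orbit. So we only have to
consider the union of the orbits of $(a,0,0,0,0)$ and $(b,b,0,0,0)$, with $a$
and $b$ coprime. Then $\abs\Omega=50$ and
$\hat D_\Omega=0.2\,T_1+0.8\,T_2$, where $T_1$ belongs to the axial orbit and
$T_2$ to the diagonal one.

If $a$ is odd, the shift by $(\pi,\dots,\pi)$ changes the sign of $T_1$ and
fixes $T_2$. We use convexity and $\Psi(0.8y)\le0.8^3\Psi(y)$ to get
\begin{align*}
\Lambda(\Omega)&\le\tfrac12\int\Psi(0.2\abs{T_1}+0.8\,T_2)
+\tfrac12\int\Psi(0.8\,T_2)\\
&\le0.2\cdot0.551+\tfrac12(0.8+0.8^3)\cdot0.207<0.25.
\end{align*}
If $a$ is even, Lemma \ref{lem-parity} allows us to take $a=2$ and $b=1$. With
$S$ and $Q$ as above, $T_1=2Q-1$ and $\hat D_\Omega=S^2-0.2(1-Q)\le S^2$. So
$\Lambda(\Omega)\le0.207$. In both cases \eqref{BLambda} finishes the proof.
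\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
If $d=5$ and $\Omega$ is a single axial orbit, the model is a dilate of the
nearest-neighbour self-avoiding walk on $\Z^5$. For that walk the three
assertions of the theorem are proved in \cite{HSa,HSb}. In all other cases we
apply Theorem \ref{thm-main} with $D=D_\Omega$ and $\lambda=1$, using
Proposition \ref{prop-five} if $d=5$. The number of walks is
$\abs\Omega^nc_n$, and by symmetry $\Sigma$ is a multiple of the identity.
\end{proof}

\subsection{Identification of the Parameters}

The constants are given by the same expressions as for small $\lambda$ (see
\cite{BS,BR}). With $\pi_m=\sum_x\Pi_m(x)$, Section \ref{sec-clt} shows that
\begin{gather*}
\mu^{-1}=1-\sum_{m\ge2}\pi_m\mu^{-m},\qquad
\alpha^{-1}=1+\sum_{m\ge2}(m-1)\pi_m\mu^{-m},\\
\Sigma=\alpha\sum_xxx^T\Bigl[\mu^{-1}D(x)+\sum_{m\ge2}\mu^{-m}\Pi_m(x)\Bigr],
\end{gather*}
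and that these series converge absolutely.

\appendix
\section{Comparison with Simple Random Walk}\label{app-srw}

Let $X_q\deff\frac1q\sum_{i=1}^q\cos\theta_i$, with independent uniform
angles. The moments of $X_q$ are the return probabilities of simple random
walk on $\Z^q$. For the nearest-neighbour distribution, the following lemma
reduces to a monotonicity in the dimension of the kind used in \cite{HSb}.

\begin{lem}\label{lem-compare}
Let $\varphi\in\cD$ and $q\le d$. For every continuous convex function
$\Phi:[-1,1]\to[0,\infty]$ we have $\int\Phi(\hat\varphi)\le\E\Phi(X_q)$.
\end{lem}

\begin{proof}
The measure $\varphi$ is a mixture of the $\beta_x$. Choose linearly
independent vectors $v_1,\dots,v_q$ in the orbit of $x$. Then
\begin{equation*}
\hat\beta_x(k)=\frac1{\abs\Gamma}\sum_{\gamma\in\Gamma}\frac1q\sum_{i=1}^q
\cos(k\cdot\gamma v_i).
\end{equation*}
For each $\gamma$, the map $k\mapsto(k\cdot\gamma v_i)_{i\le q}$ is a
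surjective homomorphism of tori, so it preserves the uniform distribution.
Thus $\hat\varphi$ is a mixture of functions which all have the law of $X_q$.
Now apply Jensen's inequality.
\end{proof}

We put $\rho_q\deff\E[X_q^2/(1-X_q)]=\sum_{n\ge2}\E X_q^n$ and
$\cB_q\deff\E g(X_q)$. These numbers are given by the classical integrals for
the lattice Green function and its convolution square at the origin,
\begin{equation*}
1+\rho_q=\int_0^\infty e^{-t}I_0(t/q)^q\,dt,\qquad
1+2\rho_q+\cB_q=\int_0^\infty te^{-t}I_0(t/q)^q\,dt,
\end{equation*}
where $I_0$ is the modified Bessel function. For $q=5$ the first integral lies
between $1.1563$ and $1.1564$, and the second is less than $1.9350$. For $q=6$
the first lies between $1.1169$ and $1.1170$, and the second is less than
$1.5143$. We collect the values we need in a table, whose last column defines
$w_q$.
\begin{center}
\begin{tabular}{c|ccc|cc|c}
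$q$&$\E X_q^2$&$\E X_q^4$&$\E X_q^6$&$\rho_q\le$&$\cB_q\le$&$w_q$\\ \hline
$5$&$0.1$&$0.027$&$0.0109$&$0.1564$&$0.6224$&$0.0597$\\
$6$&$1/12$&$11/576$&$415/62208$&$0.1170$&$0.2805$&$0.042$
\end{tabular}
\end{center}

\begin{lem}\label{lem-numbers}
Let $d\ge5$ and $q=\min(d,6)$. For $\beta,\varphi\in\cD$ and
$t=\hat\beta_+\hat\varphi^2$,
\begin{equation*}
\int\frac{\hat\beta^2}{1-\hat\beta}\le\rho_q,\qquad
\int\frac{\hat\beta_+}{1-\hat\beta_+}\le0.315,\qquad
\int\frac t{1-t}\le w_q.
\end{equation*}
\end{lem}

\begin{proof}
Write $X=X_q$. The first bound is a case of Lemma \ref{lem-compare}. By the
same lemma, the second integral is at most
$\E X_++\rho_q\le\frac12(\E X^2)^{1/2}+\rho_q\le0.315$. For the third,
H\"older's inequality, Lemma \ref{lem-compare} and the symmetry of $X$ give
\begin{equation*}
\int t^n\le(\E X_+^{3n})^{1/3}(\E\abs X^{3n})^{2/3}=2^{-1/3}\,\E\abs X^{3n}.
\end{equation*}
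We sum over $n\ge1$ and use $s^9/(1-s^3)\le\frac23s^8/(1-s^2)$ for
$0\le s<1$. The result is at most
\begin{equation*}
2^{-1/3}\Bigl[(\E X^2\,\E X^4)^{1/2}+\E X^6
+\tfrac23\bigl(\rho_q-\E X^2-\E X^4-\E X^6\bigr)\Bigr]\le w_q.\qedhere
\end{equation*}
\end{proof}

\section{The Lace Expansion}\label{app-lace}

\subsection{Definition of the Lace Functions}

We recall the expansion of \cite{BS}. Proofs can be found in
\cite[Sections 5.2 and 5.4]{MS} and in \cite[Appendix B]{BR}. The statements
concern a single path with nonzero steps, so they do not depend on $D$.

There are nonnegative functions $J^{(N)}[a,b]$ of the intersection pattern of
the path on $[a,b]$, given by sums over laces with $N$ edges, with the
following properties. If $J[a,a+1]\deff1$, and
$J[a,b]\deff\sum_{N\ge1}(-\lambda)^NJ^{(N)}[a,b]$ for $b\ge a+2$, then
\begin{equation}\label{KJK}
K[0,n]=\sum_{m=1}^nJ[0,m]\,K[m,n].
\end{equation}
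For $N=1$ we have
$J^{(1)}[0,m]=U_{0m}\prod_{st\ne0m}(1-\lambda U_{st})$. For $N\ge2$, a lace
corresponds to a division of $[0,m]$ into $2N-1$ consecutive intervals, where
only those numbered $3,5,\dots,2N-3$ may have length zero. Its contribution to
$J^{(N)}[0,m]$ is at most the product of $K$ over these intervals. It vanishes
unless the positions of the path at the $2N$ division points have the form
\begin{equation}\label{pattern}
x_0,\quad x_1,x_0,\quad x_2,x_1,\quad\dots,\quad x_{N-1},x_{N-2},\quad x_{N-1}.
\end{equation}

For $m\ge2$ we define the invariant functions
\begin{equation*}
\Pi_m^{(N)}(x)\deff\lambda^N\sum_{\substack{\omega:0\to x\\ \abs\omega=m}}
D(\omega)J^{(N)}[0,m],\qquad\Pi_m\deff\sum_{N\ge1}(-1)^N\Pi_m^{(N)}.
\end{equation*}
Summing \eqref{KJK} over paths gives \eqref{recursion}. Iterating \eqref{KJK}
writes $K[0,n]$ as a sum, over all divisions of $[0,n]$ into blocks, of
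products of $J$'s. For $0\le t<n$ we may single out the block which contains
$[t,t+1]$ and resum the others. This gives
\begin{equation}\label{block}
K[0,n]=\sum_{0\le i\le t<i+m\le n}K[0,i]\,J[i,i+m]\,K[i+m,n].
\end{equation}

\subsection{Bounds on the Lace Functions}

For $N=1$ we cut the loop at any time $j$ and obtain
\begin{equation}\label{Pi1}
\Pi_m^{(1)}(x)\le\lambda\,\delta_0(x)\,(C_j*C_{m-j})(0)\qquad(1\le j\le m-1).
\end{equation}
For $N\ge2$ we put $u_i=x_i-x_{i-1}$ in \eqref{pattern} and find
\begin{equation}\label{diagram}
\Pi^{(N)}(x)\le\lambda^N\!\!\sum_{u_1+\dots+u_{N-1}=x}\!\!H(u_1)H(u_{N-1})
\prod_{i=1}^{N-1}H(u_i)\prod_{i=1}^{N-2}G(u_i+u_{i+1}).
\end{equation}
This holds for each coefficient of the power series in $z$.

We call the factors $H(u_1)$ and $H(u_{N-1})$ \emph{end lines}, the factors
$H(u_i)$ with $2\le i\le N-2$ \emph{inner lines}, and the remaining factors
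\emph{$G$-lines}. Fix the argument of one line to be $y$, and sum the weight
in \eqref{diagram} over everything else, including $x$. Since all functions
are even, the result can be written in terms of \eqref{fdef}. It equals
\begin{align}
&\lambda H(y)\,f_{N-2}(y)&&\text{for an end line},\label{endline}\\
&\lambda G(y)\,(f_{i-1}*f_{N-2-i})(y)&&\text{for }G(u_i+u_{i+1}),
\label{Gline}\\
&\lambda^2H(y)\,(G*f_{i-2})(y)\,(G*f_{N-2-i})(y)
&&\text{for the inner line }H(u_i).\label{innerline}
\end{align}
In each case the first function of $y$ is the chosen line.

\begin{lem}\label{lem-weighted}
For $n\ge1$, with sums over $a,b\ge0$,
\begin{align*}
\sum_x(1-\cos k\cdot x)\,\Pi^{(2n+1)}(x)
&\le n\sum_{a+b+1=n}\pair{V_k}{f_{2a}*f_{2b}},\\
\sum_x(1-\cos k\cdot x)\,\Pi^{(2n)}(x)
&\le n\sum_{a+b+1=n}\pair{V_k}{f_{2a-1}*f_{2b}}.
\end{align*}
\end{lem}

\begin{proof}
Since $2(1-\cos t)=\abs{1-e^{it}}^2$, the triangle and Cauchy--Schwarz
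inequalities give $1-\cos(t_1+\dots+t_n)\le n\sum_j(1-\cos t_j)$. For
$N=2n+1$ we apply this to $x=\sum_{a=0}^{n-1}(u_{2a+1}+u_{2a+2})$ and use
\eqref{Gline}. For $N=2n$ we apply it to
$x=u_1+\sum_{a=1}^{n-1}(u_{2a}+u_{2a+1})$. The terms with $a\ge1$ are again
given by \eqref{Gline}. The summand $u_1$ gives the term $a=0$, by
\eqref{endline} and $f_{-1}=\delta_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} P.~Billingsley, \emph{Convergence of Probability Measures},
2nd ed., Wiley, 1999.

\bibitem{BHK} E.~Bolthausen, R.~van der Hofstad and G.~Kozma, Lace expansion
for dummies, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{54}
(2018).

\bibitem{BR} E.~Bolthausen and C.~Ritzmann, A central limit theorem for
convolution equations and weakly self-avoiding walks, arXiv:math/0103218
(2001).

\bibitem{BFF} A.~Bovier, G.~Felder and J.~Fr\"ohlich, On the critical
properties of the Edwards and the self-avoiding walk model of polymer chains,
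\emph{Nuclear Phys. B} \textbf{230} (1984).

\bibitem{BS} D.~Brydges and T.~Spencer, Self-avoiding walk in 5 or more
dimensions, \emph{Comm. Math. Phys.} \textbf{97} (1985).

\bibitem{DMPS} H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade, A random
walk approach to high-dimensional critical phenomena, arXiv:2605.21438 (2026).

\bibitem{Er} P.~Erd\H{o}s, On a lemma of Littlewood and Offord,
\emph{Bull. Amer. Math. Soc.} \textbf{51} (1945).

\bibitem{HKS} S.~Handa, Y.~Kamijima and A.~Sakai, A survey on the lace
expansion for the nearest-neighbor models on the BCC lattice,
\emph{Taiwanese J. Math.} \textbf{24} (2020).

\bibitem{HHS} T.~Hara, R.~van der Hofstad and G.~Slade, Critical two-point
functions and the lace expansion for spread-out high-dimensional percolation
and related models, \emph{Ann. Probab.} \textbf{31} (2003).

\bibitem{HSa} T.~Hara and G.~Slade, Self-avoiding walk in five or more
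dimensions. I. The critical behaviour, \emph{Comm. Math. Phys.} \textbf{147}
(1992).

\bibitem{HSb} T.~Hara and G.~Slade, The lace expansion for self-avoiding walk
in five or more dimensions, \emph{Rev. Math. Phys.} \textbf{4} (1992).

\bibitem{He} M.~Heydenreich, Long-range self-avoiding walk converges to
$\alpha$-stable processes, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}
\textbf{47} (2011).

\bibitem{HS} R.~van der Hofstad and G.~Slade, A generalised inductive approach
to the lace expansion, \emph{Probab. Theory Related Fields} \textbf{122}
(2002).

\bibitem{MS} N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk},
Birkh\"auser, 1993.

\bibitem{S1} G.~Slade, The diffusion of self-avoiding random walk in high
dimensions, \emph{Comm. Math. Phys.} \textbf{110} (1987).

\bibitem{S2} G.~Slade, The scaling limit of self-avoiding random walk in high
dimensions, \emph{Ann. Probab.} \textbf{17} (1989).

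\bibitem{S3} G.~Slade, \emph{The Lace Expansion and its Applications},
Lecture Notes in Math. 1879, Springer, 2006.

\end{thebibliography}
\end{document}
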